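# A Tight Single-letter Upper Bound for the Distillation of Isotropic Nonlocal Boxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that no number of copies of an isotropic nonlocal box can be wired into a box with a larger CHSH value. Beigi and Gohari proved this for boxes at or above Tsirelson's bound, by means of maximal correlation. Their argument does not cover the nonlocal boxes strictly inside the quantum set when common randomness is allowed. In this paper, we prove the conjecture on this remaining range. We adapt the spectrum analysis that Kang and Ulukus developed for correlated sources, and apply it to the difference between the given boxes and a local reference. This yields a data processing inequality that is tight for every number of copies. We also show that the undistillable nonlocal quantum boxes contain an open set, and that the bound extends to joint quantum measurements on a family of states realizing the isotropic boxes.

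## I. Introduction

The distillation problem for nonlocal boxes is the following. A *box* is a conditional distribution $P(a,b|x,y)$, with $x,y\in\{0,1\}$ and $a,b\in\{-1,1\}$, in which the law of $a$ does not depend on $y$ and the law of $b$ does not depend on $x$. Its CHSH value is
$$S(P)=\sum_{x,y}H_{xy}\,E[ab|x,y],\qquad H=\begin{bmatrix}1&1\\1&-1\end{bmatrix}.$$
This value is at most $2$ for local boxes [1] and at most $2\sqrt2$ for quantum boxes [2], and it can reach $4$ in general [3]. Alice and Bob hold $n$ independent copies of $P$ and unlimited common randomness, but cannot communicate. They build a new box by using their copies adaptively, which is called a *wiring*. What is the supremum $S^*(P)$ of the CHSH value of the new box, over all $n$ and all wirings?

Forster, Winkler and Wolf [4], and Brunner and Skrzypczyk [5], found nonlocal boxes with $S^*(P)>S(P)$. No such protocol has been found for the *isotropic* boxes
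$$P_\eta(a,b|x,y)=\tfrac14\left(1+\eta H_{xy}\,ab\right),\qquad 0\le\eta\le1,$$
which have $S(P_\eta)=4\eta$. The conjecture, stated for instance in [6], is that
$$S^*(P_\eta)=4\eta\qquad\text{for all }\tfrac12<\eta<1. \tag{1}$$
Short [7] excluded distillation from two copies, and Forster [8] from up to nine copies. Høyer and Rashid [9] studied non-adaptive protocols by Fourier analysis. Dukaric and Wolf [10] realized the quantum isotropic boxes by mixed entangled states and obtained a bound valid for all $n$, which limits distillation without excluding it. Beigi and Gohari [6] proved (1) for $\eta\ge1/\sqrt2$. To our knowledge, the range $1/2<\eta<1/\sqrt2$ has remained open. We settle it here.

The known approach uses the following result of [6]. Define the maximal correlation of a box as the largest, over $(x,y)$, of the maximal correlation of its two outputs. Then a wiring of copies of a box, without common randomness, cannot increase this quantity.

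For $P_\eta$ the maximal correlation is $\eta$. Consider a deterministic wiring. Let $\mu,\nu\in\mathbb R^2$ list the means of Alice's and Bob's final outputs, and let $\sigma,\tau$ list their standard deviations. Since $\|\mu\|^2+\|\sigma\|^2=\|\nu\|^2+\|\tau\|^2=2$, the new box satisfies
$$\begin{aligned}S&\le\mu^TH\nu+\eta(\sigma_0+\sigma_1)(\tau_0+\tau_1)\\&\le\sqrt2\,\|\mu\|\|\nu\|+2\eta\,\|\sigma\|\|\tau\|\le\max\{2\sqrt2,\,4\eta\}.\end{aligned}\tag{2}$$
Averaging extends (2) to all wirings. For $\eta<1/\sqrt2$, however, (2) is only Tsirelson's bound. The loss comes from the means, which maximal correlation does not control.

Our method comes from the work of Kang and Ulukus [11] on the multiple access channel with correlated sources, which builds on Witsenhausen [12]. They normalize a joint distribution matrix by its marginals. Independent copies then become a Kronecker power, and local processing becomes multiplication by contractions, so that an $n$-letter constraint is controlled by single-letter singular values. We construct such a matrix for a box. Before taking singular values, we subtract a multiple of the Kronecker power belonging to a local box. The subtracted part obeys Bell's inequality, and the multiple can be chosen so that the means no longer cause a loss.

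## II. Some Preliminaries

In this section, we express wirings in matrix form. We write $\|\cdot\|$ for the Euclidean norm of a vector and for the largest singular value of a matrix. The zeroth Kronecker power of a matrix is the scalar $1$.

In a *deterministic wiring*, Alice receives an input $s$ from a finite set and opens her $n$ boxes one at a time. She chooses the next box and its input as a function of $s$ and of the outputs seen so far. At the end she announces $A_s\in\{-1,1\}$. We may assume that she opens every box. Her *transcript* $(x^n,a^n)$ lists the inputs and outputs by box index.

Bob receives $t$, proceeds likewise in his own order, and announces $B_t$. Two transcripts that are consistent with the respective strategies occur together with probability
$$\prod_{i=1}^nP(a_i,b_i|x_i,y_i). \tag{3}$$
A general wiring is a mixture of deterministic ones. The quantities that we bound are linear in this mixture, so it suffices to treat deterministic wirings.

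Let $p_x$ and $q_y$ be the output marginals of $P$, with means $\mu_x,\nu_y$ and standard deviations $\sigma_x,\tau_y$. We assume that these standard deviations are positive. Define
$$\phi_x(a)=\frac{a-\mu_x}{\sigma_x},\qquad\psi_y(b)=\frac{b-\nu_y}{\tau_y},\qquad R_P(x,y)=E[\phi_x(a)\psi_y(b)|x,y].$$
Since $\{1,\phi_x\}$ and $\{1,\psi_y\}$ are orthonormal bases under $p_x$ and $q_y$,
$$P(a,b|x,y)=p_x(a)q_y(b)\left[1+R_P(x,y)\phi_x(a)\psi_y(b)\right]. \tag{4}$$
For fixed $(x,y)$, this is the binary case of the decomposition in [11, Theorem 1], with second singular value $|R_P(x,y)|$. We combine the four input pairs into one $3\times3$ matrix,
$$\tilde P=\begin{bmatrix}1&0\\0&R_P\end{bmatrix}.$$

**Theorem 1.** *Fix the marginals and a deterministic wiring. There are unit vectors $f_s,g_t\in(\mathbb R^3)^{\otimes n}$ such that, for every box $P$ with these marginals,*
$$E[A_sB_t]=f_s^T\tilde P^{\otimes n}g_t. \tag{5}$$

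*Proof.* Let $e_0,e_1$ be the standard basis of $\mathbb R^2$, and define vectors in $\mathbb R^3$ by
$$u(x,a)=p_x(a)\big(1,\ \phi_x(a)e_x\big),\qquad v(y,b)=q_y(b)\big(1,\ \psi_y(b)e_y\big).$$
By (4), $P(a,b|x,y)=u(x,a)^T\tilde P\,v(y,b)$. Set
$$f_s=\sum_{(x^n,a^n)}A_s(x^n,a^n)\bigotimes_{i=1}^nu(x_i,a_i),$$
where the sum runs over the transcripts consistent with Alice's strategy on input $s$. Define $g_t$ in the same way. Then (5) follows from (3).

To compute $\|f_s\|$, consider a table $\xi=(\xi_{i,x})$ of $2n$ independent signs with $\xi_{i,x}\sim p_x$. Run Alice's strategy with box $i$ answering input $x$ by $\xi_{i,x}$, and call the result $A_s(\xi)$. A consistent transcript $(x^n,a^n)$ occurs exactly when $\xi_{i,x_i}=a_i$ for all $i$. The indicator of this event is
$$\prod_{i=1}^np_{x_i}(a_i)\left[1+\phi_{x_i}(a_i)\phi_{x_i}(\xi_{i,x_i})\right].$$
Hence $f_s$ is the coefficient vector of $A_s(\xi)$ in the orthonormal system
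$$\bigotimes_{i=1}^n\{1,\ \phi_0(\xi_{i,0}),\ \phi_1(\xi_{i,1})\}. \tag{6}$$
It follows that $\|f_s\|^2=E[A_s(\xi)^2]=1$. The same argument, with a table $\zeta$ for Bob, gives $\|g_t\|=1$. ∎

We say that a basis function in (6) has *level* $k$ if exactly $k$ of its factors are non-constant. The matrix $\tilde P^{\otimes n}$ is block diagonal, and on level $k$ it consists of $\binom nk$ copies of $R_P^{\otimes k}$.

## III. A Data Processing Inequality for Wirings

Our inequality applies to any correlation Bell expression. For a real matrix $G$, define the *$G$-value* of a wiring as $\sum_{s,t}G_{st}E[A_sB_t]$, and let
$$c(G)=\max_{a_s,b_t\in\{-1,1\}}\sum_{s,t}G_{st}a_sb_t,\qquad q(G)=\sup_{\|u_s\|,\|v_t\|\le1}\sum_{s,t}G_{st}\,u_s^Tv_t,$$
where the vectors may have any finite dimension. We have $c(H)=2$ and $q(H)=2\sqrt2$.

A box is *local* if it is a mixture of deterministic boxes $a=a_x$, $b=b_y$. We first record two standard facts.

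**Lemma 1.** *(a) Every wiring of copies of a local box has $G$-value at most $c(G)$.*

*(b) If a real $2\times2$ matrix $R$ satisfies $|R_{xy}|\le1$ and $\sum_{x,y}H_{xy}R_{xy}=2$, then $R=R_L$ for a local box $L$ with uniform marginals. In particular, $P_{1/2}$ is local.*

*Proof.* (a) Condition on the deterministic box drawn for each copy. Then $A_s$ and $B_t$ are fixed signs.

(b) The numbers $\pi_{xy}=(1-H_{xy}R_{xy})/2$ form a probability distribution. Draw an input pair from $\pi$. There are two sign assignments for which $a_xb_y=H_{xy}$ fails at exactly that pair, and they are negatives of each other. Choose one uniformly. The resulting box has uniform marginals and correlations $H_{xy}(1-2\pi_{xy})=R_{xy}$. ∎

**Theorem 2.** *Let $L$ be a local box with the same marginals as $P$, and let $\beta\ge0$. Every wiring of $n$ copies of $P$ has $G$-value at most*
$$\beta\,c(G)+q(G)\max_{0\le k\le n}\left\|R_P^{\otimes k}-\beta R_L^{\otimes k}\right\|. \tag{7}$$

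*Proof.* The vectors in Theorem 1 are the same for $P$ and for $L$. With $\Delta=\tilde P^{\otimes n}-\beta\tilde L^{\otimes n}$, the $G$-value equals
$$\beta\sum_{s,t}G_{st}\,f_s^T\tilde L^{\otimes n}g_t+\sum_{s,t}G_{st}\,f_s^T\Delta g_t. \tag{8}$$
The first sum is the $G$-value of the same wiring applied to copies of $L$, so it is at most $c(G)$ by Lemma 1. The second is at most $q(G)\|\Delta\|$, because $\|f_s\|=1$ and $\|\Delta g_t\|\le\|\Delta\|$. By the block structure, $\|\Delta\|$ is the maximum in (7). ∎

## IV. On i.i.d. Boxes

We now choose $L$ and $\beta$ so that (7) does not depend on $n$. The singular values that arise are controlled by the following lemma.

**Lemma 2.** *Let $\alpha,\beta\ge0$ with $\alpha+\beta=1$, and let $\theta_1,\dots,\theta_k\in[0,1]$. Then*
$$0\le\prod_{i=1}^k(\alpha+\beta\theta_i)-\beta\prod_{i=1}^k\theta_i\le\alpha.$$

*Proof.* The lower bound holds because $\alpha+\beta\theta_i\ge\theta_i$. The upper bound is an equality for $k=0$ and $k=1$. For larger $k$, it follows by induction from the identity
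$$(\alpha+\beta\theta)(\alpha+\beta\theta')=\alpha+\beta\theta\theta'-\alpha\beta(1-\theta)(1-\theta'). \tag{9}$$
∎

**Theorem 3.** *Let $P$ have uniform marginals and $S(P)\ge2$. Suppose that $\|R_P\|\le1$ and that $HR_P$ is symmetric. Put*
$$\alpha=\frac{S(P)-2}{2\sqrt2-2}.$$
*Then every wiring of any number of copies of $P$ has $G$-value at most $(1-\alpha)c(G)+\alpha q(G)$. In particular, $S^*(P)=S(P)$.*

*Proof.* The matrix $O=H/\sqrt2$ is symmetric and orthogonal. The matrix $M=OR_P$ is symmetric, with $\|M\|\le1$ and $\operatorname{tr}M=S(P)/\sqrt2$. Thus $S(P)\le2\sqrt2$ and $\alpha\in[0,1]$. With $\beta=1-\alpha$, we have
$$S(P)=2\beta+2\sqrt2\,\alpha. \tag{10}$$
If $\beta=0$, the bound follows from Theorem 2 with $L=P_0$.

If $\beta>0$, let $N=(M-\alpha I)/\beta$. This matrix is symmetric, its eigenvalues are at most $1$, and its trace is $\sqrt2$ by (10). Both eigenvalues therefore lie in $[\sqrt2-1,1]$.

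The matrix $ON$ has norm at most $1$, so its entries lie in $[-1,1]$. Moreover,
$$\sum_{x,y}H_{xy}(ON)_{xy}=\sqrt2\operatorname{tr}N=2.$$
By Lemma 1, $ON=R_L$ for a local box $L$ with uniform marginals. For this box,
$$R_P^{\otimes k}-\beta R_L^{\otimes k}=O^{\otimes k}\left[(\alpha I+\beta N)^{\otimes k}-\beta N^{\otimes k}\right].$$
The bracket is diagonal in the orthonormal basis formed by Kronecker products of eigenvectors of $N$. By Lemma 2, its eigenvalues lie in $[0,\alpha]$. Theorem 2 now gives the stated bound.

For $G=H$, the bound equals $S(P)$ by (10), and one copy of $P$ attains it. ∎

## V. A Tight Upper Bound

The isotropic box has $R_{P_\eta}=\eta H$. Hence $HR_{P_\eta}=2\eta I$ and $\|R_{P_\eta}\|=\sqrt2\,\eta$, so Theorem 3 applies exactly when $1/2\le\eta\le1/\sqrt2$. This leads to our main result, which proves (1).

**Theorem 4.** *For every $\eta\in[0,1]$,*
$$S^*(P_\eta)=\max\{2,\,4\eta\}.$$
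*In particular, if $1/2\le\eta<\eta'\le1$, then wirings of copies of $P_\eta$ with common randomness can neither produce $P_{\eta'}$ nor approximate it arbitrarily well.*

*Proof.* Constant outputs attain $2$, and a single copy attains $4\eta$. For $\eta\le1/2$, the box is a mixture of $P_0$ and $P_{1/2}$, hence local, and Lemma 1 gives the upper bound. For $1/2\le\eta\le1/\sqrt2$, the upper bound is Theorem 3. For $\eta\ge1/\sqrt2$, it is the bound (2) of Beigi and Gohari. ∎

The boxes obtainable from copies of $P_\eta$ form a convex set that is closed under wirings, in the sense studied in [13], [14]. By Theorem 4, these sets are distinct for distinct $\eta\in(1/2,1/\sqrt2)$. They form a continuum of such sets between the local and the quantum boxes.

The isotropic boxes occupy only a line segment in the eight-dimensional polytope of all boxes. The next theorem shows that their undistillability survives every small perturbation, including those that bias the marginals.

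**Theorem 5.** *For every $\eta\in(1/2,1/\sqrt2)$, there is a neighborhood of $P_\eta$ in the set of all boxes on which $S^*(P)=S(P)$.*

We prove Theorem 5 in the Appendix. The box $P_\eta$ is a proper mixture of the quantum box $P_{1/\sqrt2}$ and the box $P_0$, which is interior to the local polytope. A sufficiently small neighborhood therefore consists of nonlocal quantum boxes. Thus the undistillable nonlocal quantum boxes have positive volume.

## VI. On Joint Quantum Measurements

If the boxes are realized by quantum states, the parties can also measure all of their qubits jointly. For some states this raises the CHSH value [15]. For depolarized EPR pairs, Fu, Qin, Xu and Yao [16] found the many-copy value under the assumption that the observables are traceless. We treat independent bit and phase errors, with no assumption on the observables.

Let $X,Y,Z$ be the Pauli matrices, and let $0\le v\le1$. Let $\Lambda_v$ be the channel that applies a bit flip and a phase flip independently, each with probability $(1-v)/2$. It multiplies $X$ and $Z$ by $v$, and $Y$ by $v^2$. Acting on half of an EPR pair, it produces
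$$\omega_v=\tfrac14\left(I\otimes I+v\,X\otimes X-v^2\,Y\otimes Y+v\,Z\otimes Z\right).$$
Measuring $Z$ or $X$ on one side, and $(Z\pm X)/\sqrt2$ on the other, gives the box $P_{v/\sqrt2}$.

The role of the local box is played by the following lemma. It combines phase-covariant cloning [17] with the symmetric extension argument of [18].

**Lemma 3.** *For $v\le1/\sqrt2$, all local measurements on $\omega_v^{\otimes n}$ have CHSH value at most $2$.*

*Proof.* Since $\Lambda_{vv'}=\Lambda_v\circ\Lambda_{v'}$, it suffices to take $v=1/\sqrt2$. Let $|0\rangle,|1\rangle$ denote the eigenvectors of $Y$. Consider the isometry
$$|0\rangle\mapsto|00\rangle,\qquad|1\rangle\mapsto(|01\rangle+|10\rangle)/\sqrt2,$$
and mix it equally with the isometry obtained by exchanging the labels $0$ and $1$. Each one-qubit marginal of this channel fixes $I$, halves $Y$, and multiplies off-diagonal entries by $1/\sqrt2$. Both marginals therefore equal $\Lambda_v$.

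Apply this channel to Bob's half of each of $n$ EPR pairs. Perform his first measurement on the first outputs and his second measurement on the second outputs. All four correlations are those of $\omega_v^{\otimes n}$. The outcomes $B_0,B_1$ now have a joint law that does not depend on Alice's input, so the CHSH value is at most $E|B_0+B_1|+E|B_0-B_1|=2$. ∎

**Theorem 6.** *For every $n\ge1$, the largest CHSH value of $\omega_v^{\otimes n}$ under arbitrary local measurements is $\max\{2,\,2\sqrt2\,v\}$.*

*Proof.* Both values are attained with one copy. By Lemma 3, we may assume that $v\ge v_0=1/\sqrt2$. Write $v=\alpha+\beta v_0$ with $\alpha,\beta\ge0$ and $\alpha+\beta=1$.

Two-outcome measurements correspond to Hermitian operators $A,B$ of norm at most $1$. Their Pauli coefficient vectors $f,g$ have norm at most $1$, and
$$\operatorname{tr}\left[(A\otimes B)\,\omega_v^{\otimes n}\right]=f^TT_v^{\otimes n}g,\qquad T_v=\operatorname{diag}(1,v,-v^2,v).$$
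The matrix $T_v^{\otimes n}-\beta T_{v_0}^{\otimes n}$ is diagonal, with entries $\pm(v^k-\beta v_0^k)$ for $0\le k\le2n$. Its norm is at most $\alpha$ by Lemma 2. Splitting the CHSH value as in (8) and using Lemma 3, we obtain the bound $2\beta+2\sqrt2\,\alpha=2\sqrt2\,v$. ∎

## VII. Some Simple Examples

First, take the isotropic box that wins the CHSH game with probability $0.8$, that is, $\eta=0.6$. The bound (2) gives $2\sqrt2\approx2.83$. Theorem 4 gives $2.4$, which is the value of a single copy.

Next, take a box with uniform marginals in which one of Alice's settings is noisier than the other:
$$R_P=\begin{bmatrix}0.7&0.7\\0.4&-0.4\end{bmatrix},\qquad HR_P=\begin{bmatrix}1.1&0.3\\0.3&1.1\end{bmatrix}.$$
Here $\|R_P\|=0.7\sqrt2<1$. Theorem 3 gives $S^*(P)=S(P)=2.2$, although the box is far from isotropic.

Finally, take the means $\mu=\nu=(7/9,\,1/3)$ and $R_P=H/2$. The probabilities in (4) are non-negative, and the four correlations $E[ab|x,y]$ are $65/81$, $5/9$, $5/9$ and $-1/3$. This box has maximal correlation $1/2$, the same as the local box $P_{1/2}$, yet its CHSH value is $182/81>2$. Monotonicity of maximal correlation alone therefore cannot prove (1) near $\eta=1/2$.

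## VIII. Conclusion

We represented adaptive wirings as bilinear forms in a Kronecker power, and bounded these forms after subtracting a local reference. The resulting bound is tight for isotropic boxes between the local and quantum limits. Together with the theorem of Beigi and Gohari, it shows that no nonlocal isotropic box can be distilled. Whether Theorem 5 extends to $\eta\ge1/\sqrt2$, and whether Theorem 6 holds for depolarizing noise, are not settled here.

## Appendix: Proof of Theorem 5

Suppose that the theorem fails. Then there are boxes $P\to P_\eta$ and deterministic wirings of them whose CHSH values $S'$ satisfy $S'>S(P)$. All limits below are taken along this sequence, and the number of copies may vary arbitrarily. We show that the wirings approach the use of a single box, and then that any small departure from a single box lowers the value.

We regard $A_s$ and $B_t$ as functions of the tables $\xi$ and $\zeta$ from Theorem 1. The *weight* of a function on level $k$ is the sum of its squared coefficients on that level.

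Denote the $2n$ independent standardized entries of a table by $\chi_r$. The means of $P$ tend to zero, so eventually $|\chi_r|\le2$. Hoeffding's inequality then gives an absolute constant $C$ such that
$$\|\ell\|_{L^6}\le C\|\ell\|_{L^2}\qquad\text{for all }\ell=c_0+\sum_{r\ge1}c_r\chi_r. \tag{11}$$

We need the following lemma. Part (a) is a qualitative form of the Friedgut–Kalai–Naor theorem [19], and part (b) is a standard level-one estimate. We include proofs because our variables are biased.

**Lemma 4.** *(a) If $F$ is $\pm1$-valued and its weight above level one tends to zero, then $\Pr(F\ne F^\circ)\to0$ for some $F^\circ$ that is a constant sign or plus or minus one table entry.*

*(b) If $|D|\le2$ and $\Pr(D\ne0)=\varepsilon$, then the weight of $D$ on levels zero and one is at most $4C^2\varepsilon^{5/3}$.*

*Proof.* (a) Let $\ell=c_0+\sum_rc_r\chi_r$ be the projection of $F$ on levels zero and one. Then
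$$E|\ell^2-1|\le\|\ell-F\|_{L^2}\|\ell+F\|_{L^2}\to0.$$
By (11), $E|\ell^2-1|^3$ is bounded. The Cauchy–Schwarz inequality therefore gives $E(\ell^2-1)^2\to0$.

For $1\le r<r'$, the products $\chi_r\chi_{r'}$ are orthonormal, and $E[(\ell^2-1)\chi_r\chi_{r'}]=2c_rc_{r'}$. Number the entries so that $|c_1|=\max_{r\ge1}|c_r|$. By Bessel's inequality,
$$\Big(\sum_{r\ge2}c_r^2\Big)^2\le2\sum_{1\le r<r'}c_r^2c_{r'}^2\to0.$$
Thus $\|F-c_0-c_1\chi_1\|_{L^2}\to0$. Take $F^\circ=\operatorname{sgn}(c_0+c_1\chi_1)$, with $\operatorname{sgn}0=1$. Wherever $F\ne F^\circ$, we have $|F-c_0-c_1\chi_1|\ge1$, and the claim follows.

(b) Let $\ell$ be the projection of $D$ on levels zero and one. By Hölder's inequality and (11),
$$\|\ell\|_{L^2}^2=E[D\ell]\le2\varepsilon^{5/6}\,C\|\ell\|_{L^2}.$$
∎

We also use the following consequence of $\|H\|=\sqrt2$. For any matrix $K$ and any vectors $u_s,v_t$,
$$\sum_{s,t}H_{st}\,u_s^TKv_t\le\frac{\|K\|}{\sqrt2}\left(\|u_0\|^2+\|u_1\|^2+\|v_0\|^2+\|v_1\|^2\right). \tag{12}$$

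*Step 1: The weight above level one vanishes.* Put $\rho=\sqrt2\,\eta$ and $\rho_0=1/\sqrt2$. Write $\rho=\alpha+\beta\rho_0$ with $\alpha+\beta=1$. Then $\alpha,\beta>0$ and $2\beta+2\sqrt2\,\alpha=4\eta$.

Let $\delta\to0$ be the largest absolute value of a mean of $P$. Construct $L$ from $P_{1/2}$ as follows. Each party independently, with probability $\delta$, replaces its output by a private random sign of mean $\mu_x/\delta$ or $\nu_y/\delta$. If $\delta=0$, take $L=P_{1/2}$. The box $L$ is local and has the marginals of $P$, and
$$R_L(x,y)=\frac{(1-\delta)^2H_{xy}}{2\sigma_x\tau_y}\to\frac{H_{xy}}2.$$
Since $\|R_P\|\to\rho<1$ and $\|R_L\|\to\rho_0<1$, we have, uniformly in $k$,
$$\left\|R_P^{\otimes k}-\beta R_L^{\otimes k}\right\|\to\rho^k-\beta\rho_0^k.$$
The limit equals $\alpha$ for $k=0,1$. For $k\ge2$, Lemma 2 and (9) give
$$\rho^k\le(\alpha+\beta\rho_0)(\alpha+\beta\rho_0^{k-1})\le\alpha+\beta\rho_0^k-\gamma,\qquad\gamma=\alpha\beta(1-\rho_0)^2>0.$$

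Let $W_k$ be the total weight of $A_0,A_1,B_0,B_1$ on level $k$, so that $\sum_kW_k=4$. Applying (12) to each level of the second sum in (8), we obtain
$$S'\le4\eta-\frac{\gamma}{\sqrt2}\sum_{k\ge2}W_k+o(1).$$
Since $S'>S(P)\to4\eta$, it follows that $S'\to4\eta$ and $\sum_{k\ge2}W_k\to0$.

*Step 2: The wiring is close to a single box.* Let $A_s^\circ,B_t^\circ$ be the approximations given by Lemma 4(a). They also form a wiring, with coefficient vectors $f_s^\circ,g_t^\circ$. These vectors are within $o(1)$ of $f_s,g_t$, and eventually $\|\tilde P^{\otimes n}\|=1$. Hence the CHSH value $S^\circ$ of this wiring tends to $4\eta>2$.

Up to $o(1)$, the correlation of $A_s^\circ$ and $B_t^\circ$ is $\pm1$ if both are constant, $\pm\eta$ if both read the same box, and $0$ otherwise. Suppose that Alice has $i$ constant outputs and Bob has $j$. If $i=j=2$, then $S^\circ\le2$. In all other cases,
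$$S^\circ\le ij+(2-i)(2-j)\eta+o(1),$$
and this is at most $2+o(1)$ unless $i=j=0$.

Eventually, then, no output is constant and each of the four signed correlations is $\eta+o(1)$. So all four functions read the same box, which we call box $1$. We can write
$$A_s^\circ=\kappa_s\,\xi_{1,x(s)},\qquad B_t^\circ=\kappa'_t\,\zeta_{1,y(t)},\qquad\kappa_s\kappa'_tH_{x(s)y(t)}=H_{st}, \tag{13}$$
with signs $\kappa_s,\kappa'_t$. Since $H$ has rank two, the maps $x(\cdot)$ and $y(\cdot)$ are bijections. Therefore $S^\circ=S(P)$ exactly.

*Step 3: A small departure cannot help.* Let $\varepsilon_s=\Pr(A_s\ne A_s^\circ)$ and $\varepsilon'_t=\Pr(B_t\ne B_t^\circ)$, and let $\varepsilon\to0$ be the sum of these four probabilities. With $d_s=f_s-f_s^\circ$ and $d'_t=g_t-g_t^\circ$,
$$S'-S^\circ=\sum_{s,t}H_{st}\left[d_s^T\tilde P^{\otimes n}g_t^\circ+(f_s^\circ)^T\tilde P^{\otimes n}d'_t+d_s^T\tilde P^{\otimes n}d'_t\right]. \tag{14}$$

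The vector $\sum_tH_{st}\tilde P^{\otimes n}g_t^\circ$ is the coefficient vector of the function
$$h_s(\xi)=\sum_tH_{st}\,\kappa'_t\Big[\nu_{y(t)}+\tau_{y(t)}\sum_xR_P(x,y(t))\,\phi_x(\xi_{1,x})\Big].$$
By (13) and $HH^T=2I$, we have $h_s=2\eta A_s^\circ+o(1)$, uniformly in $\xi$. The difference $A_s-A_s^\circ$ equals $-2A_s^\circ$ on an event of probability $\varepsilon_s$ and vanishes elsewhere. Hence
$$\sum_tH_{st}\,d_s^T\tilde P^{\otimes n}g_t^\circ=E[(A_s-A_s^\circ)h_s]=-(4\eta+o(1))\,\varepsilon_s.$$
The same calculation applies to Bob. The first two terms of (14) thus contribute $-(4\eta+o(1))\varepsilon$ in total.

The four differences have total weight $4\varepsilon$. By Lemma 4(b), only $O(\varepsilon^{5/3})$ of this weight lies on levels zero and one. On the higher levels, $\tilde P^{\otimes n}$ has norm at most $\|R_P\|^2=\rho^2+o(1)$. By (12), the last term of (14) contributes at most
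$$(2\sqrt2\,\rho^2+o(1))\,\varepsilon=(4\eta\rho+o(1))\,\varepsilon.$$
Combining these estimates with $S^\circ=S(P)$ gives
$$S'-S(P)\le-\big(4\eta(1-\rho)-o(1)\big)\,\varepsilon.$$
Since $\rho<1$, the right side is eventually non-positive. This contradicts $S'>S(P)$. ∎

## References

[1] J. F. Clauser, M. A. Horne, A. Shimony and R. A. Holt, "Proposed experiment to test local hidden-variable theories," *Phys. Rev. Lett.*, vol. 23, p. 880, 1969.

[2] B. S. Tsirelson, "Quantum generalizations of Bell's inequality," *Lett. Math. Phys.*, vol. 4, pp. 93–100, 1980.

[3] S. Popescu and D. Rohrlich, "Quantum nonlocality as an axiom," *Found. Phys.*, vol. 24, pp. 379–385, 1994.

[4] M. Forster, S. Winkler and S. Wolf, "Distilling nonlocality," *Phys. Rev. Lett.*, vol. 102, 120401, 2009.

[5] N. Brunner and P. Skrzypczyk, "Nonlocality distillation and postquantum theories with trivial communication complexity," *Phys. Rev. Lett.*, vol. 102, 160403, 2009.

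[6] S. Beigi and A. Gohari, "Monotone measures for non-local correlations," *IEEE Trans. Inf. Theory*, vol. 61, no. 9, pp. 5185–5208, 2015.

[7] A. J. Short, "No deterministic purification for two copies of a noisy entangled state," *Phys. Rev. Lett.*, vol. 102, 180502, 2009.

[8] M. Forster, "Bounds for nonlocality distillation protocols," *Phys. Rev. A*, vol. 83, 062114, 2011.

[9] P. Høyer and J. Rashid, "Optimal protocols for nonlocality distillation," *Phys. Rev. A*, vol. 82, 042118, 2010.

[10] D. D. Dukaric and S. Wolf, "A limit on non-locality distillation," arXiv:0808.3317, 2008.

[11] W. Kang and S. Ulukus, "A single-letter upper bound for the sum rate of multiple access channels with correlated sources," arXiv preprint, Nov. 2005.

[12] H. S. Witsenhausen, "On sequences of pairs of dependent random variables," *SIAM J. Appl. Math.*, vol. 28, pp. 100–113, 1975.

[13] J. Allcock, N. Brunner, N. Linden, S. Popescu, P. Skrzypczyk and T. Vértesi, "Closed sets of nonlocal correlations," *Phys. Rev. A*, vol. 80, 062107, 2009.

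[14] B. Lang, T. Vértesi and M. Navascués, "Closed sets of correlations: answers from the zoo," *J. Phys. A*, vol. 47, 424029, 2014.

[15] Y.-C. Liang and A. C. Doherty, "Better Bell-inequality violation by collective measurements," *Phys. Rev. A*, vol. 73, 052116, 2006.

[16] H. Fu, M. Qin, H. Xu and P. Yao, "Nonlocal games and self-tests in the presence of noise," arXiv preprint, 2025.

[17] D. Bruß, M. Cinchetti, G. M. D'Ariano and C. Macchiavello, "Phase-covariant quantum cloning," *Phys. Rev. A*, vol. 62, 012302, 2000.

[18] B. M. Terhal, A. C. Doherty and D. Schwab, "Symmetric extensions of quantum states and local hidden variable theories," *Phys. Rev. Lett.*, vol. 90, 157903, 2003.

[19] E. Friedgut, G. Kalai and A. Naor, "Boolean functions whose Fourier transform is concentrated on the first two levels," *Adv. Appl. Math.*, vol. 29, pp. 427–437, 2002.
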